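\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\V}{\mathcal V}
\newcommand{\A}{\mathfrak A}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}

\begin{document}
\title{A bi-orderable group that does not coarsely embed\\ into Hilbert space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
We construct a finitely generated bi-orderable group with no coarse embedding into Hilbert space. It is a central extension of a wreath product $\Z\wr G$, where $G$ is residually torsion-free nilpotent and its Cayley graph contains a suitable sequence of finite graphs of large girth. It follows that there is a finitely generated simple group of homeomorphisms of the line with no such embedding.
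\end{abstract}

\section*{Introduction}

A group is \emph{left-orderable} if it carries a total order invariant under left multiplication, and \emph{bi-orderable} if the order can be chosen invariant on both sides. The countable left-orderable groups are exactly the countable groups of increasing homeomorphisms of the line; see \cite{DNR}. A basic problem is to understand which restrictions such an action imposes on a group. Here we consider restrictions on its large-scale geometry.

Let $\Gamma$ be a finitely generated group with a word length $|\cdot|$. A map $\Phi$ from $\Gamma$ to a Hilbert space is a \emph{coarse embedding} if it is Lipschitz and $\|\Phi(\gamma)-\Phi(\gamma')\|\to\infty$ uniformly as $|\gamma^{-1}\gamma'|\to\infty$. This is a very weak requirement. It is met by all exact groups, among them the amenable, hyperbolic and linear ones \cite{Yu,GHW}. Nevertheless, it implies the coarse Baum--Connes conjecture and the Novikov conjecture \cite{Yu,STY}.

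The first groups with no coarse embedding were found by Gromov \cite{Gromov,AD}. Their Cayley graphs weakly contain expanders. Osajda made these embeddings isometric \cite{Os1}, and he also built residually finite groups that are not exact \cite{Os2}. Arzhantseva and Tessera obtained non-embeddable groups without expanders by taking wreath products over such groups \cite{AT2}. These constructions rest on graphical small cancellation, which gives no control on orderability. To our knowledge, no left-orderable group was known to fail coarse embeddability. We show that even a two-sided order does not suffice.

\medskip\noindent{\bf Theorem A:} {\em There is a finitely generated bi-orderable group that does not coarsely embed into Hilbert space.}\medskip

Coarse embeddability passes to finitely generated subgroups. Every countable bi-orderable group embeds in a two-generated bi-orderable group \cite{Neumann}, and every countable left-orderable group embeds in a finitely generated simple left-orderable group \cite{DS}. Hence we obtain

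\medskip\noindent{\bf Corollary:} {\em There are a two-generated bi-orderable group, and a finitely generated simple group of homeomorphisms of the line, that do not coarsely embed into Hilbert space.}\medskip

In particular, coarse embeddability cannot be the route to the Novikov conjecture for all groups acting on the line or the circle. Nor can it be deduced for Thompson's group $F$ from bi-orderability alone.

In his work on free products, Rivas \cite{Rivas} assembles finite pieces of infinitely many actions into one ordering of a free group. We need to assemble infinitely many finite pieces of Cayley graphs into one ordered group. Now each piece imposes relations, and these must leave room for the later pieces. The outcome is the following.

\medskip\noindent{\bf Theorem B:} {\em There are a finitely generated residually torsion-free nilpotent group $G$, finite connected subgraphs $Y_m$ of its Cayley graph, and integers $\ell_m\to\infty$, with the following properties. Let $P_m$ be the set of elements $g^{-1}h$, where $g,h$ are at distance $\ell_m$ in $Y_m$.

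$(i)$ Every vertex of $Y_m$ has degree at least $3$, and $Y_m$ has girth at least $50\ell_m$.

$(ii)$ If $g,h$ are at distance $j\le 2\ell_m$ in $Y_m$ and $g^{-1}h\in P_l$, then $l=m$ and $j=\ell_m$.}\medskip

The group of Theorem A is obtained by placing a lamp at each point of $G$, and declaring that two lamps differing by an element of $P_m$ have commutator $z_m^{\pm1}$, with $z_m$ central. An uncertainty principle along the random walk on $Y_m$ then shows that $z_m$ cannot be seen to go to infinity from a Hilbert space.

Several ingredients have precedents. Graphs of large girth obstruct exactness by Willett \cite{Willett}; they are used for this purpose in \cite{AO,Os1,Os2}, where the labels are chosen at random and walls are kept at each stage. Sending walls to generators of a right-angled Artin group is due to Haglund and Wise \cite{HW}. Proposition \ref{fill} plays the role that Wise's quotient theorems \cite{Wise} play for finite covers, and it uses a partially commutative Magnus expansion as in \cite{DK}. Central extensions of lamplighter groups go back to Hall \cite{Hall}. Our obstruction is a form of the relative expansion of \cite{AT1,AT2}. The proofs below do not depend on these works.

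The construction does not answer the following.

\medskip\noindent{\bf Question:} Does every finitely generated residually torsion-free nilpotent group coarsely embed into Hilbert space?

\section{Walls in a unipotent representation}

From now on, $F$ is the free group on a set $S$ of $d=10^4$ letters, and \emph{word} means reduced word. Vector spaces in Sections 1 and 2 are over $\Q$. A subset of a finite-dimensional space is \emph{closed} if it is the common zero set of some polynomials.

\begin{defn}
A \emph{wall system} $\V$ consists of a finite-dimensional space $V$ with a unipotent action of $F$, vectors $e_s$ ($s\in S$) whose orbits span $V$, and a closed, reflexive, symmetric, $F$-invariant relation $\sim$ on $V$. The \emph{wall} of the edge from $g$ to $gs$ is the vector $ge_s$. The \emph{walls of a word} are the walls $W_1,\dots,W_k$ of the successive edges of its path from $id$.
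\end{defn}

Let $Q$ be the image of $F$ in $GL(V)$, and let
$$A=\langle x_W,\ W\in V\mid [x_W,x_{W'}]=id \text{ if } W\sim W'\rangle .$$
The group $Q$ acts on $A$ by permuting the generators. Define $\theta:F\to A\rtimes Q$ by $\theta(s)=x_{e_s}s$, and let $K(\V)$ be its kernel. For a word $u=s_1^{\epsilon_1}\cdots s_k^{\epsilon_k}$, the $A$-component of $\theta(u)$ is
$$\alpha(u)=x_{W_1}^{\epsilon_1}\cdots x_{W_k}^{\epsilon_k}.$$
We write $\alpha_h$ for the product of the first $h$ factors.

We say that $\V'$ \emph{refines} $\V$ if $K(\V)\subseteq K(\V')$ and there is an equivariant linear map $V'\to V$ sending $e'_s$ to $e_s$. All our refinements come from the next lemma.

\begin{lem}\label{refine}
Let $M$ be a finite-dimensional representation of $A\rtimes Q$ on which $F$ acts unipotently through $\theta$. Let $W\mapsto m_W$ be a $Q$-equivariant map $V\to M$. Let $A$ act trivially on $V$, and let $\sim'$ be a closed, reflexive, symmetric, $(A\rtimes Q)$-invariant relation on $V\oplus M$. Put $v(W)=(W,m_W)$. Assume that, whenever $W\sim W'$, the element $x_W$ fixes $m_{W'}$ and $v(W)\sim'v(W')$.

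Then the vectors $e_s'=v(e_s)$, the span $V'$ of their $F$-orbits, and $\sim'$ form a refinement $\V'$ of $\V$. The walls of a word in $\V'$ are $(W_h,\alpha_{h-1}m_{W_h})$.
\end{lem}

\noindent{\em Proof:} The formula for the walls follows from the definitions, since $x_{W_h}$ fixes $m_{W_h}$. Let $\hat A$ be the right-angled Artin group of $(V\oplus M,\sim')$, with generators $x'_v$. It contains the group $A'$ of $\V'$ as a retract. By the hypotheses, the rules $x_W\mapsto x'_{v(W)}x_W$ and $q\mapsto q$ define a homomorphism $A\rtimes Q\to\hat A\rtimes(A\rtimes Q)$. Its composition with $\theta$ is $g\mapsto\alpha'(g)\theta(g)$. So, if $\theta(g)=id$, then $\alpha'(g)=id$ and $g$ acts trivially on $V'$. $\hfill\square$

\begin{defn}
A word is \emph{$L$-separated} in $\V$ if its walls satisfy $W_i\ne W_j$ for $0<j-i\le2L$, and $W_i\not\sim W_j$ for $L\le j-i\le 2L$.
\end{defn}

On the positions of such a word, let $\lhd$ be the transitive closure of the relation ``$i<j$ and $W_i\not\sim W_j$''. We shall use two immediate facts.
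\begin{itemize}
\item[$(S1)$] If $j-i\ge L$, then $i\lhd j$.
\item[$(S2)$] If $i<j$ and $W_i=W_j$, then $i+L<j$ and $W_{i+L}\not\sim W_i$.
\end{itemize}

Finally, fix a basis of $V$ in which $F$ is upper unitriangular, and let $T$ be the group of all upper unitriangular matrices. Given a finite set $O\subset V$, a tuple of vectors is an \emph{$O$-tuple} if some $t\in T$ sends all its entries into $O$. The $T$-orbit of a tuple is an affine subspace, so the $O$-tuples of a given length form a closed set. A word is an \emph{$O$-word} if its walls form an $O$-tuple. Subwords and inverses of $O$-words are $O$-words.

\section{Proof of Theorem B}

We alternate two refinements. The first one tells apart exponentially many walls while keeping the growth of the group slow. This allows us to choose a sparse random set of walls $O$ that supports a finite graph with many cycles. The second one makes the fundamental group of this graph solvable, and it preserves separation for the words that do not follow $O$ for long.

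\subsection{A refinement of slow growth}

\begin{prop}\label{slow}
Given $\V$ and $L$, there is $C$ such that, for every $r\ge2$, there is a refinement $\V'$ with these properties.

$(i)$ Words that are $L$-separated in $\V$ are $L$-separated in $\V'$. Those of length at most $2r+1$ have pairwise distinct walls in $\V'$.

$(ii)$ We have $\dim V'\le r^C$. For $R\ge2$, the ball of radius $R$ in $F$ has at most $\exp(r^C\log R)$ images in $GL(V')$.
\end{prop}

\noindent{\em Proof:} The letter $C$ denotes various constants depending only on $\V$ and $L$. By unipotence, the walls generate a lattice in $V$. In a basis of this lattice, the walls of edges in the ball of radius $R\geq2$ have integer coordinates bounded by $R^C$.

Take finitely many polynomials defining $\sim$, and multiply them by all polynomials of degree at most $L^2$. The products span a space $I$ of polynomials on $V\times V$, of degree at most some $\kappa$, that vanish on $\sim$. The evaluations at any $L^2$ or fewer distinct pairs outside $\sim$ are linearly independent on $I$. Fix a basis of $I$ with integer coefficients.

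Let $c=2r$. Let $\mathcal M$ have as a basis the sequences $(W_k,\dots,W_0)$ in $V$ with $0\le k\le c$ and $W_a\not\sim W_{a-1}$ for all $a$. Let $X_W$ be the operator that adds $W$ at the left end of a sequence if the result is allowed, and gives $0$ otherwise. Then $X_WX_{W'}=0$ when $W\sim W'$. So $x_W\mapsto1+X_W$ and the diagonal action of $Q$ make $\mathcal M$ a representation of $A\rtimes Q$. The one-term sequence $m_W=(W)$ is fixed by $x_{W'}$ when $W'\sim W$.

Fix $B=(B_1,\dots,B_c)\in I^c$, to be chosen below. For $q\in Q$ and a polynomial $P$ on $V$ of degree at most $\kappa$, consider the functional
$$\lambda_{k,P,q}(W_k,\dots,W_0)=P(W_k)\prod_{a=1}^kB_a(qW_a,qW_{a-1}),$$
which is zero on sequences of other lengths. The span of these functionals is $Q$-invariant. It is also invariant under $X_W$: we have $\lambda_{0,P,q}\circ X_W=0$ and, because $B_k$ vanishes on $\sim$,
$$\lambda_{k,P,q}\circ X_W=\lambda_{k-1,P',q},\qquad P'=P(W)\,B_k(qW,q\,\cdot).$$
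Let $M$ be the quotient of $\mathcal M$ by their common kernel. Expand $\lambda_{k,P,q}$, for $P$ a monomial, as a polynomial in the entries of $q$. Its degree is at most $\kappa c$, in a fixed number of variables. So all our functionals lie in the span of a list of at most $r^C$ \emph{coefficient functionals}, and $\dim M\le r^C$.

The space $M$ is graded by $k$. Each $X_W$ raises the degree, and $Q$ acts unipotently on each graded piece, since its dual consists of polynomials of bounded degree. Hence $F$ acts unipotently on $M$. Apply Lemma \ref{refine}, with $\sim'$ the pullback of $\sim$ to $V\oplus M$. The first assertion of $(i)$ is then clear.

For the second one, by equivariance it is enough to treat an $L$-separated word of length $1<j\le c+1$ with $W_1=W_j=W$. We must ensure that $\alpha_{j-1}m_W\neq m_W$ in $M$. In $\mathcal M$,
$$\alpha_{j-1}m_W-m_W=\sum\pm(W_{h_k},\dots,W_{h_1},W),$$
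where the sum runs over the \emph{chains} $h_k<\dots<h_1<h_0=j$ with $k\ge1$ and $W_{h_a}\not\sim W_{h_{a-1}}$. Chains exist by $(S2)$. Let $k$ be their greatest length. If $h_a<h'_a$ are the $a$-th terms of two longest chains, then $h_a\lhd h_a'$ is impossible, for otherwise we could splice them into a longer chain. By $(S1)$, the possible $a$-th terms lie in an interval of $L$ positions, so they have distinct walls. Therefore distinct longest chains give distinct sequences, and for each $a$ at most $L^2$ pairs $(W_{h_a},W_{h_{a-1}})$ occur. By the choice of $I$,
$$\lambda_{k,1,id}(\alpha_{j-1}m_W-m_W)$$
is a nonzero polynomial in $B$, of degree at most $c$. The product of these polynomials over all the words considered has degree at most $c(2d)^{c+2}$. So it is nonzero at some $B$ with integer coordinates bounded by $e^{Cr}$. We use this $B$, and $(i)$ follows.

For an edge in the ball of radius $R$, the $M$-component of the new wall is a signed sum of at most $(R+1)^c$ sequences of old walls from that ball. The coefficient functionals take integer values on it, bounded by $\exp(Cr^2\log R)$. So the ball carries at most $\exp(r^C\log R)$ new walls. Now $V'$ has a basis of walls from the ball of radius $\dim V'+1$, and a matrix is determined by the images of this basis. This gives $(ii)$, after enlarging $C$. $\hfill\square$

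\subsection{A refinement that makes a subgroup solvable}

Fix a wall system $\V$, a finite set $O\subset V$ and an integer $n$. A \emph{rearrangement} of a sequence $(W_1,\dots,W_k)$ is a reordering that keeps the relative position of $W_i$ and $W_j$ whenever $W_i\not\sim W_j$. The sequence is \emph{alive} if no rearrangement has two equal consecutive terms, or $n$ consecutive terms forming an $O$-tuple.

\begin{lem}\label{algebra}
Given finitely many alive sequences, there are a finite-dimensional graded algebra $\A$, a unipotent action of $Q$ on $\A$ by graded automorphisms, and an equivariant map $W\mapsto X_W$ from $V$ to the part of degree one, such that:

$(i)$ $X_W^2=0$, and $X_WX_{W'}=X_{W'}X_W$ if $W\sim W'$;

$(ii)$ $X_{W_1}\cdots X_{W_n}=0$ for every $O$-tuple $(W_1,\dots,W_n)$;

$(iii)$ $X_{W_1}\cdots X_{W_k}\ne0$ for each of the given sequences.
\end{lem}

\noindent{\em Proof:} Let $(W_1,\dots,W_k)$ be alive. Choose a polynomial $\psi(V_1,\dots,V_k)$ that equals $1$ at this sequence and vanishes on the following closed sets, none of which contains it:
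\begin{itemize}
\item $\{V_i\sim V_j\}$ when $W_i\not\sim W_j$, and $\{V_i=V_j\}$ when $W_i\ne W_j$;
\item $\{(V_i)_{i\in J}\text{ is an $O$-tuple}\}$, for each set $J$ such that $(W_i)_{i\in J}$ is not one;
\item each permuted copy of $(W_1,\dots,W_k)$ different from it.
\end{itemize}
Let $\Sigma$ be the set of permutations $\sigma$ with $\sigma(i)<\sigma(j)$ whenever $i<j$ and $W_i\not\sim W_j$. Put
$$\varphi(V_1,\dots,V_k)=\sum_{\sigma\in\Sigma}\psi(V_{\sigma(1)},\dots,V_{\sigma(k)}).$$
Then $\varphi(W_1,\dots,W_k)\ge1$.

Suppose that $V_a\sim V_{a+1}$. For $\sigma\in\Sigma$, let $i=\sigma^{-1}(a)$ and $j=\sigma^{-1}(a+1)$. If $W_i\not\sim W_j$, the term of $\sigma$ vanishes both before and after exchanging $V_a$ and $V_{a+1}$. The other terms are permuted by the exchange. So the exchange does not change $\varphi$.

Suppose now that $(V_1,\dots,V_k)$ has two equal consecutive terms, or $n$ consecutive terms forming an $O$-tuple. If the term of $\sigma$ were nonzero, the rearrangement that puts $W_i$ in place $\sigma(i)$ would have the same defect. So $\varphi(V_1,\dots,V_k)=0$.

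Let $\kappa$ bound the degrees of the polynomials $\varphi$ attached to the given sequences. Let $E$ be the dual of the space of polynomials on $V$ of degree at most $\kappa$, and let $X_W\in E$ be evaluation at $W$. These vectors span $E$. Let $\A$ be the tensor algebra of $E$ modulo $(i)$, $(ii)$ and all degrees exceeding the lengths of the given sequences. Each $\varphi$ is a linear functional on the corresponding $E^{\otimes k}$, and we have just checked that it descends to $\A$. This proves $(iii)$. $\hfill\square$

\begin{prop}\label{fill}
Given $\V$, $O$, and positive integers $L$ and $N$, let $L'=N+2L$. There is a refinement $\V'$ with these properties.

$(i)$ A word that is $L$-separated in $\V$ and contains no $O$-word of length $N$ is $L'$-separated in $\V'$.

$(ii)$ For $q\in Q$, let $H_q$ be the subgroup of the words that act trivially on $V$ and have all their walls in $q^{-1}O$. Then $H_q$ has solvable image in $F/K(\V')$.
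\end{prop}

\noindent{\em Proof:} Let $n=4L'+2$. Take a word as in $(i)$ and positions $i,j$ with $L\le j-i\le2L'$. Let $\mu$ be the subsequence of the walls $W_h$ with $i\lhd h\lhd j$, and let $\bar\mu$ be its reverse. Let $\sigma_k$ be the sequence $(W_i,\mu,W_j,\bar\mu)$ repeated $k$ times. We claim that $\sigma_1$ is alive, and that $\sigma_n$ is alive if $j-i\ge L'$.

Call the displayed copies of $W_i$ and $W_j$ \emph{markers}. By the definition of $\lhd$, a rearrangement keeps the markers in order, and it moves no other term across a marker. Two consecutive terms therefore come from a single copy of $\mu$ or $\bar\mu$ together with its adjacent markers. They correspond to positions $h<h'$ of the word. If $W_h=W_{h'}$, then by $(S2)$ the term $W_{h+L}$ belongs to this copy and must stay between them. So consecutive terms are never equal.

The length of $\sigma_1$ is less than $n$, so $\sigma_1$ is alive. In a rearrangement of $\sigma_n$, any $n$ consecutive terms contain two markers, hence a whole copy of $\mu$ or $\bar\mu$. By $(S1)$, this copy contains $W_{i+L},\dots,W_{j-L}$. If $j-i\ge L'$, these are at least $N$ consecutive walls of the word, so they do not form an $O$-tuple. The claim is proved.

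Up to the action of $F$, there are finitely many such alive sequences. Let $\A$ be given by Lemma \ref{algebra} for them. Send $x_W$ to $1+X_W$, whose inverse is $1-X_W$, and let $A$ act on $\A$ by conjugation. Then $F$ acts unipotently on $\A$ through $\theta$. Apply Lemma \ref{refine} with $M=\A$, $m_W=X_W$, and
$$(W,X)\sim'(W',X')\iff X=X'\ \text{ or }\ (XX')^n=(X'X)^n=0 .$$
Its hypotheses hold because $W\sim W'$ implies $(X_WX_{W'})^2=0$. The second components of the new walls are $X_h'=\alpha_{h-1}X_{W_h}\alpha_{h-1}^{-1}=\alpha_hX_{W_h}\alpha_h^{-1}$.

Take $i,j$ as above. Divide the positions $h$ between them into three classes: those for which $i\lhd h$ fails, those with $i\lhd h\lhd j$, and the rest. If $h<h'$ and $W_h\not\sim W_{h'}$, the class of $h$ does not come after that of $h'$. Hence $\alpha_i^{-1}\alpha_{j-1}=u_1u_0u_2$, where the three factors are the products over the three classes. Here $u_1$ commutes with $X_{W_i}$, and $u_2$ commutes with $X_{W_j}$. It follows that $(X'_iX'_j)^k$ is conjugate to
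$$(X_{W_i}\,u_0\,X_{W_j}\,u_0^{-1})^k .$$
Up to sign, the component of highest possible degree of this element is the product along $\sigma_k$.

Thus $X_i'X_j'\ne0$ for $L\le j-i\le 2L'$. Since $(X_i')^2=0$, this gives $X'_i\ne X_j'$. For $0<j-i<L$, the old walls are already distinct. For $L'\le j-i\le2L'$, we also get $(X_i'X_j')^n\ne0$. This proves $(i)$.

For $(ii)$, the elements $X'_h$ attached to words of $H_q$ lie in the non-unital subalgebra generated by the $X_W$ with $W\in q^{-1}O$. In this subalgebra, any product of $n$ elements is zero. So all the new walls of these words are pairwise $\sim'$-related. The subgroup of $H_q$ acting trivially on $V'$ therefore has abelian image under $\theta'$, and the quotient of $H_q$ by this subgroup is nilpotent. $\hfill\square$

\subsection{Choosing the graphs}\label{induction}

We construct wall systems $\V_0,\mathcal U_1,\V_1,\mathcal U_2,\V_2,\dots$, each refining the previous one. With them come finite sets $O_m$ of walls of $\mathcal U_m$, integers $\ell_m>2\ell_{m-1}$, and integers $L_m\to\infty$. The notion of $O_m$-word always refers to $\mathcal U_m$. A word is
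\begin{itemize}
\item \emph{$m$-good} if, for all $1\le l\le m$, it contains no $O_l$-word of length $\ell_l$;
\item \emph{$m$-admissible} if, for all $1\le l\le m$, it contains no $O_l$-word of length $100\ell_l$.
\end{itemize}
Let $\mathcal F_l$ be the set of $(l-1)$-good $O_l$-words of length $\ell_l$. A word that is not $m$-good contains a word of $\mathcal F_l$ for some $l\le m$. Let $Q_m$ be the image of $F$ in the representation of $\mathcal U_m$. We view its Cayley graph as a labelled multigraph. We shall ensure the following, with $(b)$, $(c)$ and $(d)$ for $m\ge1$.
\begin{itemize}
\item[$(a)$] Every $m$-admissible word is $L_m$-separated in $\V_m$.
\item[$(b)$] $|\mathcal F_m|\le250^{\ell_m}$.
\item[$(c)$] The Cayley graph of $Q_m$ contains a finite connected graph $Y'_m$ with at least $5/2$ times as many edges as vertices. The walls of its edges lie in $O_m$, and its non-backtracking paths have $(m-1)$-good labels.
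\item[$(d)$] The labels of the loops at a vertex of $Y'_m$ form a group with solvable image in $F/K(\V_m)$.
\end{itemize}

To begin, take $V_0=\Q^S\oplus\Q^S$, with the action $g(a,b)=(a+(\sum_sb_s)\bar g,\,b)$, where $\bar g\in\Z^S$ is the abelianization of $g$. Let $e_s=(0,\bar s)$, and let $\sim$ be equality. The walls correspond to the edges of the grid $\Z^S$. So $(a)$ holds with $L_0=1$. Put $\ell_0=1$.

Assume that stage $m$ is complete. Below, \emph{good} means $m$-good. Take $r\ge\ell_m$ large, and let $\mathcal U_{m+1}$, with space $U$, be given by Proposition \ref{slow} for $\V_m$, $L_m$ and $r$. Then
\begin{equation}\label{distinct}
\text{an $m$-admissible word of length at most $2r$ has pairwise distinct walls in $U$.}
\end{equation}
Constants $C$ will not depend on $r$. By Proposition \ref{slow}$(ii)$, the balls of $Q_{m+1}$ cannot double in size at every step up to radius $r^{C}$, for a suitable $C$. So there is a ball $D$, with $|D|\le\exp(r^C)$, such that the next ball has at most $2|D|$ elements.

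Let $X$ be the graph formed by the $d|D|$ edges $(q,qs)$ with $q\in D$ and $s\in S$. It has at most $2|D|$ vertices. Let $\Omega$ be the set of walls of its edges. Choose $O\subseteq\Omega$ by keeping each wall independently with probability $p=10^{-3}$.

\medskip\noindent{\em Many edges survive.} Keep the edges of $X$ whose wall is in $O$. Their expected number is $10|D|$. Then delete each kept edge lying on a path of kept edges whose label is in some $\mathcal F_l$, $l\le m$. Such a label is $m$-admissible. By (\ref{distinct}), a given path with this label is kept with probability $p^{\ell_l}$. By $(b)$, the expected number of deleted edges is at most
$$2|D|\sum_l\ell_l\,(250p)^{\ell_l}\le2|D|\sum_{j\ge1}j4^{-j}<|D|.$$
The number of remaining edges has mean at least $9|D|$ and never exceeds $d|D|$. So it is at least $5|D|$ with probability at least $4/d$. In that case, some component $Y'_{m+1}$ of the remaining graph satisfies $(c)$, with $O_{m+1}=O$.

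\medskip\noindent{\em Few words survive.} For $t\in GL(U)$, let $Z_k(t)$ be the number of good words of length $k$ whose walls are all sent into $O$ by $t$. We show that, with probability tending to $1$ as $r\to\infty$,
\begin{equation}\label{thin}
Z_r(t)\le240^r\quad\text{for all } t\in GL(U).
\end{equation}
The good words of length at most $r$ form a tree. Any two of its edges lie on a path whose label is a concatenation of two good words, hence is $m$-admissible. By (\ref{distinct}), the edges of this tree have distinct walls.

Fix $t$, and let $a_k=2^r120^k$. Condition on the first $k$ levels of the tree, and suppose that $Z_k(t)\le a_k$. Then $Z_{k+1}(t)$ is dominated by a binomial variable of mean $2dp\,a_k=a_{k+1}/6$. It exceeds $a_{k+1}$ with probability at most $(e/6)^{a_{k+1}}\le2^{-2^r}$. Hence $Z_r(t)>240^r$ has probability at most $r2^{-2^r}$.

This event depends on $t$ only through its restriction to those walls of the tree that it sends into $\Omega$. The restriction, including its domain, is determined by a basis chosen among these walls together with the images of that basis. So there are at most
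$$\big(1+(2d)^{r+1}|\Omega|\big)^{\dim U}\le\exp(r^C)$$
possibilities. A union bound proves the assertion.

\medskip
For $r$ large, we can thus fix $O_{m+1}=O$ satisfying both $(c)$ and (\ref{thin}). Let us count the good $O$-words of length $kr$. For each of them, choose $t$ sending its walls into $O$, and cut the word into $k$ blocks of length $r$. Call a block \emph{new} if one of its walls is outside the span of the walls of the preceding blocks. At most $\dim U$ blocks are new. Record their positions, their letters, and the images of their walls under $t$. There are at most $\big((k+1)(2d|O|)^r\big)^{\dim U}$ records.

Given the record and a prefix $g$ made of whole blocks, the map $t$ is known on the span of the walls of $g$. Fix an extension $t_0\in GL(U)$ of this partial map. If the next block is not new, it is one of the words counted by $Z_r(t_0g)$. So the total number of words is at most
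$$\big((k+1)(2d|O|)^r\big)^{\dim U}\,240^{kr}.$$
This is at most $250^{kr}$ for large $k$. Take such a $k\geq3$ and put $\ell_{m+1}=kr$. Then $(b)$ holds.

Finally, let $\V_{m+1}$ and $L_{m+1}$ be given by Proposition \ref{fill} for $\mathcal U_{m+1}$, $O_{m+1}$, $L=L_m$ and $N=100\ell_{m+1}$. Its two conclusions give $(a)$ and $(d)$. The induction is complete.

\subsection{The limit group}

Let $G$ be the image of $F$ in $\prod_mGL(V_m)$. It is residually torsion-free nilpotent and maps onto every $Q_m$. Since each system refines the previous ones, $K(\V_m)$ acts trivially on every $V_j$. So $G$ is a quotient of every $F/K(\V_m)$.

\begin{lem}\label{nontrivial}
A nonempty word that, for every $l$, contains no $O_l$-word of length $50\ell_l$ is nontrivial in $G$.
\end{lem}

\noindent{\em Proof:} Passing to a conjugate subword $w$, we may assume that the word is cyclically reduced. Append to $w$ its first letter. The result is $m$-admissible for all $m$. If $2L_m\ge|w|$, its first and last walls in $\V_m$ are distinct by $(a)$. They would coincide if $w$ acted trivially on $V_m$. $\hfill\square$

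\medskip
Lift $Y'_m$ to a connected subgraph of the Cayley graph of $G$. This lift is a regular covering of $Y'_m$, and its deck group is solvable by $(d)$. Using a F\o lner set of the deck group, we find in it a finite subgraph with at least twice as many edges as vertices.

The labels of non-backtracking paths in the lift are $(m-1)$-good $O_m$-words. Such a word of length less than $50\ell_m$ satisfies the hypothesis of Lemma \ref{nontrivial}, so the lift has girth at least $50\ell_m$. Removing a vertex of degree at most $2$ preserves the inequality between edges and vertices. Repeated removal therefore ends at a nonempty graph of minimal degree at least $3$. Let $Y_m$ be one of its components. This proves part $(i)$ of Theorem B.

For $(ii)$, let $u$ label a geodesic of length $j\le2\ell_m$ in $Y_m$, and let $w$ label a geodesic of length $\ell_l$ in $Y_l$. Suppose that $u=w$ in $G$. For every $i$, an $O_i$-word contained in $u$ has length at most $2\ell_i$. This follows from goodness if $i<m$, and from the length of $u$ if $i\ge m$. The same holds for $w$. So the $O_i$-words contained in the reduced form of $uw^{-1}$ have length at most $4\ell_i$. By Lemma \ref{nontrivial}, $u$ and $w$ are the same word, and $j=\ell_l$. The case $l>m$ is impossible because $\ell_l>2\ell_m$. The case $l<m$ is impossible because $u$ is $(m-1)$-good while $w$ is an $O_l$-word. Theorem B is proved. $\hfill\square$

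\section{Proof of Theorem A}

\subsection{The group}

Let $G$, $Y_m$ and $P_m$ be as in Theorem B. The sets $P_m$ are symmetric. By $(ii)$, they are pairwise disjoint and do not contain $id$. Being residually torsion-free nilpotent, $G$ has a bi-ordering $\preceq$; see \cite{DNR}.

Let $\mathcal Z$ be the free abelian group with basis $z_1,z_2,\dots$. Define a bilinear map $\omega:\Z[G]\times\Z[G]\to\mathcal Z$ by
$$\omega(g,h)=\begin{cases}z_m&\text{if } g^{-1}h\in P_m\text{ and } g\prec h,\\ 0&\text{if there is no such } m\text{ or } h\preceq g.\end{cases}$$
Let $\Lambda=\Z[G]\times\mathcal Z$, with the product
$$(a,z)(a',z')=(a+a',\,z+z'+\omega(a,a')).$$
This is a nilpotent group of class two. The elements $b_g=(g,0)$ satisfy
\begin{equation}\label{comm}
[b_g,b_h]=z_m^{\pm1}\ \text{ if } g^{-1}h\in P_m,\qquad [b_g,b_h]=id\ \text{ if } g^{-1}h\notin\textstyle\bigcup_mP_m .
\end{equation}
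Since $\omega$ is invariant under left translations, $G$ acts on $\Lambda$, fixing $\mathcal Z$. We set
$$\Gamma=\Lambda\rtimes G .$$
This group is generated by $S$ and $b=b_{id}$, and $gb=b_gg$ for $g\in G$.

The group $\Gamma$ is bi-orderable. Indeed, order $\Z[G]$ by the sign of the coefficient at the greatest element of the support, and give $\mathcal Z$ any group order. The resulting orders on the successive quotients $G$, $\Z[G]$ and $\mathcal Z$ are invariant under conjugation by $\Gamma$. So they combine lexicographically into a bi-ordering.

\subsection{A spectral gap}

For a unitary operator $U$, put $E(U)=(2+U+U^*)/4$. This is a positive contraction, and $1-E(U)=(1-U)^*(1-U)/4$. Hence
\begin{equation}\label{E}
\|E(U)\xi\|^2\le\|\xi\|^2-\tfrac14\|U\xi-\xi\|^2,\qquad \|E(U)\xi-\xi\|\le\tfrac12\|U\xi-\xi\|.
\end{equation}

\begin{lem}\label{pair}
Let $U,V$ be unitaries with $\|UV\xi-VU\xi\|\ge\|\xi\|$ for all $\xi$. Then $\|E(U)E(V)\|^2\le79/80$.
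\end{lem}

\noindent{\em Proof:} Let $\|\xi\|=1$ and $\eta=E(V)\xi$. Put $x=\|V\xi-\xi\|$ and $y=\|U\eta-\eta\|$. By (\ref{E}), we have $\|E(U)\eta\|^2\le1-(x^2+y^2)/4$ and $\|U\xi-\xi\|\le x+y$. Then
$$1\le\|UV\xi-VU\xi\|\le2\|U\xi-\xi\|+2x\le4x+2y,$$
so $x^2+y^2\ge1/20$. $\hfill\square$

\medskip
Let $Y$ be a finite graph, and let $(U_y)_{y\in Y}$ be unitaries on a Hilbert space $\mathcal H$. On the maps $f:Y\to\mathcal H$, with the norm $\|f\|^2=\sum_y\deg(y)\|f(y)\|^2$, consider the operators
$$(\mathsf Pf)(y)=\frac1{\deg(y)}\sum_{y'\text{ adjacent to }y}f(y'),\qquad(\mathsf Df)(y)=E(U_y)f(y).$$
Both are self-adjoint contractions.

\begin{prop}\label{gap}
There is $c_0>0$ such that the following holds for all large $\ell$. Let $Y$ have minimal degree at least $3$ and girth at least $50\ell$. Suppose that $(U_y,U_{y'})$ satisfies the hypothesis of Lemma \ref{pair} when $y,y'$ are at distance $\ell$, and that $U_y,U_{y'}$ commute when they are at any other distance at most $2\ell$. Then $\|\mathsf{DPD}\|\le1-c_0$.
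\end{prop}

\noindent{\em Proof:} Write $E_y=E(U_y)$, and let $n=7\ell$. For the simple random walk $y_0,\dots,y_n$, put
$$\pi=E_{y_0}E_{y_1}^2\cdots E_{y_{n-1}}^2E_{y_n}.$$
Then $((\mathsf{DPD})^nf)(y_0)$ is the expectation of $\pi f(y_n)$. Reversing the walk replaces $\pi$ by its adjoint. So self-adjointness and the Schur test give
\begin{equation}\label{schur}
\|\mathsf{DPD}\|^n=\|(\mathsf{DPD})^n\|\le\max_{y_0}\mathbb E\|\pi\|.
\end{equation}

By the girth assumption, the walk takes place in a tree that is isometrically embedded in $Y$. At each step, its distance from any vertex visited so far increases by one with probability at least $2/3$, and otherwise decreases by one. By Hoeffding's inequality, this distance gains at least $k/6$ in $k$ steps, except with probability $e^{-k/72}$.

Let $\tau$ be the first time at which the set of visited vertices has diameter $\ell$. Except with probability $e^{-\ell/12}$, we have $\tau\le6\ell$. In that case, let $x_0$ be the first visited vertex that is at distance $\ell$ from $y_\tau$. Put $k=\lfloor\ell/2\rfloor$ and $a=\lfloor k/6\rfloor$. By the Markov property at $\tau$, the distance from $x_0$ to $y_{\tau+k}$ is at least $\ell+a$, except with probability $e^{-k/72}$.

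Assume that both events occur, and let $x_0,x_1,\dots$ be the geodesic from $x_0$ to $y_{\tau+k}$. It separates from the geodesic $[x_0,y_\tau]$ at an index between $\ell-k$ and $\ell$. Hence $x_1,\dots,x_a$ are visited before time $\tau$, and $x_{\ell+1},\dots,x_{\ell+a}$ are visited between times $\tau$ and $\tau+k$.

The factors of $\pi$ with times less than $\tau$ commute with each other, since their vertices form a set of diameter less than $\ell$. The same holds for the factors with times from $\tau$ to $\tau+k$. We may therefore gather the factors $E_{x_i}$ at the right end of the first group, and the factors $E_{x_{\ell+i}}$ at the left end of the second. All other factors are contractions. Moreover, $E_{x_i}$ commutes with $E_{x_{\ell+j}}$ when $i\ne j$. By Lemma \ref{pair},
$$\|\pi\|\le\Big\|\prod_{i=1}^aE_{x_i}\prod_{i=1}^aE_{x_{\ell+i}}\Big\|=\Big\|\prod_{i=1}^aE_{x_i}E_{x_{\ell+i}}\Big\|\le(79/80)^{a/2}.$$
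Altogether,
$$\mathbb E\|\pi\|\le e^{-\ell/12}+e^{-k/72}+(79/80)^{a/2}\le e^{-c\ell}$$
for an absolute constant $c>0$ and all large $\ell$. By (\ref{schur}), $\|\mathsf{DPD}\|\le e^{-c/7}$. $\hfill\square$

\subsection{End of the proof}

Suppose that $\Phi$ is a coarse embedding of $\Gamma$ into a Hilbert space, and fix $\varepsilon<c_0/(3\sqrt6)$. By Schoenberg's theorem \cite{Sch}, for each $t>0$ there are unit vectors $\xi_\gamma$, in a Hilbert space $\mathcal K$, such that
$$\langle\xi_\gamma,\xi_{\gamma'}\rangle=\exp\big(-t\|\Phi(\gamma)-\Phi(\gamma')\|^2\big).$$
Choose $t$ so small that $\|\xi_{\gamma\sigma}-\xi_\gamma\|\le\varepsilon$ for every $\gamma$ and every generator $\sigma$ of $\Gamma$. The elements $z_m$ are pairwise distinct, so $|z_m|\to\infty$. We can therefore fix $m$ so large that Proposition \ref{gap} applies to $\ell_m$, and
$$\langle\xi_{\gamma z_m},\xi_\gamma\rangle\le1/4\quad\text{for all }\gamma\in\Gamma.$$

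On $\mathcal H=\ell^2(\Lambda;\mathcal K)$, let $U_y$ ($y\in Y_m$) and $Z$ be the right translations by $b_y$ and $z_m$. Since $\Lambda$ is amenable, there is a non-negative unit vector $\phi\in\ell^2(\Lambda)$ that is moved by at most $\varepsilon$ under right translation by each $b_y$, $y\in Y_m$. Define $f:Y_m\to\mathcal H$ by
$$f(y)(\lambda)=\phi(\lambda)\,\xi_{\lambda y}.$$
Each $f(y)$ is a unit vector, and $\|f(y)-f(y')\|\le\varepsilon$ for adjacent $y,y'$. Since $\lambda b_yy=\lambda yb$, we also have $\|U_yf(y)-f(y)\|\le2\varepsilon$. Thus $\|\mathsf Pf-f\|\le\varepsilon\|f\|$ and, by (\ref{E}), $\|\mathsf Df-f\|\le\varepsilon\|f\|$. It follows that
\begin{equation}\label{almost}
\|\mathsf{DPD}f-f\|\le3\varepsilon\|f\|.
\end{equation}

On the other hand, $z_m$ is central, so $\langle Zf(y),f(y)\rangle\le1/4$. Let $\Pi$ be the spectral projection of $Z$ for the set $\{\zeta:|\zeta-1|\ge1\}$. Then
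$$\tfrac32\le\|Zf(y)-f(y)\|^2\le4\|\Pi f(y)\|^2+\big(1-\|\Pi f(y)\|^2\big),$$
which gives $\|\Pi f\|\ge\|f\|/\sqrt6$.

The projection $\Pi$ commutes with every $U_y$. By (\ref{comm}) and part $(ii)$ of Theorem B, the operators $U_y$ and $U_{y'}$ have commutator $Z^{\pm1}$ when $y,y'$ are at distance $\ell_m$ in $Y_m$, and they commute at the other distances up to $2\ell_m$. So their restrictions to $\Pi\mathcal H$ satisfy the hypotheses of Proposition \ref{gap}. Together with (\ref{almost}), this yields
$$\frac{c_0}{\sqrt6}\|f\|\le c_0\|\Pi f\|\le\|\Pi(\mathsf{DPD}f-f)\|\le3\varepsilon\|f\|,$$
contrary to the choice of $\varepsilon$. Hence $\Gamma$ has no coarse embedding into Hilbert space, and Theorem A is proved. $\hfill\square$

\end{document}
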